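\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\bE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\title{Onsager asymptotics for dilute Rashba gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider fermions or bosons in the plane with Rashba spin-orbit coupling and a repulsive pair potential. If the potential is bounded and has finite range, we determine the pressure at low density $\rho$ and temperatures of order $\rho/|\log\rho|$. It is given by Onsager's variational formula for hard needles, whatever the potential and the statistics. The limit has an isotropic--nematic transition at $T=\frac83\rho/|\log\rho|$. If the potential only decays like a power larger than two, we show that all ground states have asymptotically perfect nematic order on scales far beyond the distance between particles.
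\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a prediction of Berg, Rudner and Kivelson \cite{BRK} about two-dimensional gases with Rashba spin-orbit coupling. The kinetic energy of such a gas is minimal on a whole circle of momenta. The prediction is that at low density any repulsion which decays with a power larger than two makes the particles select an axis, and that thermal melting of the ground state leaves a nematic fluid.

Two lines of earlier work are relevant. In the physics literature the evidence comes from comparing trial states \cite{BRK,RB,SKG} and from summing ladder diagrams. The latter method was used by Yang and Sachdev \cite{YS} and by Gopalakrishnan, Lamacraft and Goldbart \cite{GLG}. It gives the effective coupling $4\pi|\sin\alpha|/|\log E|$ for two particles of small energy $E$ whose momenta enclose the angle $\alpha$. These arguments provide no lower bounds for the many-body Hamiltonian. On the mathematical side, the thermodynamics of dilute gases is well understood when the dispersion has a single minimum, see \cite{Se} for fermions and \cite{DMS,MS} for bosons in the plane. There the interaction is a correction to the ideal gas. For a circle of minima we know of no rigorous result on the pressure or on orientational order.

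We identify the scale on which the interaction changes the pressure to leading order, and we compute the pressure on that scale. At temperature $T$ the relevant densities are of order $T|\log T|$. The answer is the functional which Onsager \cite{On} introduced for classical rods, in its planar form. It depends neither on the potential nor on the statistics. The limiting pressure describes an isotropic gas up to the density $\frac38T|\log T|$ and a nematic gas above it. In physical units, with $k_0$ the radius of the circle, the transition temperature is
\[
k_BT_c\sim\frac{4\hbar^2\rho}{3m\,|\log(\rho/k_0^2)|}.
\]
The same estimates show that every state of sufficiently low energy is locally nematic. For ground states this covers the whole range of decay exponents in the prediction of \cite{BRK}. For finite range potentials the order extends over all distances $o(\rho^{-2/3})$.

The bifurcation in the planar Onsager functional was found in \cite{KR}. That it marks the global transition at fixed density was proved recently by Mun and Rosenzweig \cite{MR}, using the Lebedev--Milin inequality. We use the same inequality, with an additional term that rules out a jump of the density. Our treatment of correlations by completing squares is in the spirit of \cite{BFS,Br,GHNS}.

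The transition we obtain is a singularity of the limiting pressure, as in the van der Waals limit \cite{LP}. We do not prove long range order at a fixed density. Nor do we decide between the crystalline, smectic and ferromagnetic ground states proposed in \cite{BRK}. What we establish is the local orientational order they have in common.

\section{Preliminaries}

Let $\sigma=(\sigma_1,\sigma_2)$ be the first two Pauli matrices and $p=-i\nabla$. In units $\hbar=2m=k_0=1$, and after a rotation of the spin, the Rashba Hamiltonian on $L^2(\RR^2;\CC^2)$ is
\[
\eps=(\sigma\cdot p-1)^2 .
\]
Its symbol has eigenvalues $(|p|\mp1)^2$ and eigenvectors $u_\pm(p)=2^{-1/2}(1,\pm e^{i\theta(p)})$, where $\theta(p)$ is the polar angle. The \emph{quadrupole} $q=-\partial_1^2+\partial_2^2$ has symbol $|p|^2\cos2\theta(p)$, and $|q|\le2+2\eps$.

Unless stated otherwise, $v\ge0$ is bounded, even and compactly supported, with $\int v>0$. We consider
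\[
H_N=\sum_{i}\eps_i+\sum_{i<j}v(x_i-x_j)
\]
in $[0,R]^2$ with Dirichlet boundary conditions. For $\zeta>0$, $h\in\RR$ and small $T>0$ put
\[
\beta=\frac1T,\qquad \nu=|\log T|,\qquad \rho_*=\frac{T\nu}{4\pi},\qquad z=\frac{\zeta\nu\sqrt T}{2\sqrt\pi},
\]
and define
\[
Z_R=\sum_{N\ge0}z^N\tr e^{-\beta H_N+h\sum_iq_i},\qquad
\cP_T(\zeta,h)=\lim_{R\to\infty}\frac{\log Z_R}{\rho_*R^2}.
\]
Many-body traces are taken over antisymmetric functions throughout, or over symmetric functions throughout. The limit exists by the usual subadditivity argument \cite{Ru} and is convex in $(\log\zeta,h)$. The pressure is $T\rho_*\cP_T$. The fugacity $z$ is chosen so that the ideal gas with $h=0$ has density asymptotic to $\zeta\rho_*$.

We write $d\theta$ for the uniform probability measure on the circle. The \emph{Onsager functional} of $f\ge0$ is
\[
\Omega_{\zeta,h}(f)=\int f\Big(1-\log\frac f\zeta+h\cos2\theta\Big)d\theta
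-\frac12\iint|\sin(\theta-\theta')|f(\theta)f(\theta')\,d\theta\,d\theta' ,
\]
and $\cP(\zeta,h)=\sup_f\Omega_{\zeta,h}(f)$. This function is finite and convex in $(\log\zeta,h)$, hence continuous. Maximizers exist by weak compactness in $L^1$ and solve
\begin{equation}\label{EL}
f=\zeta\exp\big(h\cos2\theta-|\sin|*f\big).
\end{equation}
So they are positive and continuous. They form a compact set in the uniform norm when $(\zeta,h)$ ranges over a compact set.

Most of the work takes place on a torus $\TT$ of side $\ell=A/\sqrt T$, with $A\ge1$ fixed and $v$ periodized. We denote its partition function by $Z_\TT(\zeta,h)$ and set
\[
n_*=\rho_*\ell^2=\frac{A^2\nu}{4\pi}.
\]
To pass to the torus, let $0<\delta\le\frac1{10}$. Choose translates $\chi_\iota$ of a smooth function along the lattice $(1-2\delta)\ell\,\ZZ^2$, with $\sum\chi_\iota^2=1$ and $\sum|\nabla\chi_\iota|^2\le C(\delta\ell)^{-2}$. We require that $\chi_\iota$ is supported in a square of side $(1-\delta)\ell$ and equals $1$ on the concentric square of side $(1-3\delta)\ell$. Regard each support as a subset of its own copy of $\TT$. Then $I\psi=(\chi_\iota\psi)_\iota$ is an isometry. Let $H^\iota$ be the Hamiltonian of the particles in the copy $\iota$. The IMS formula and $v\ge0$ give, for small $T$,
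\begin{equation}\label{IMS}
(I^{\otimes N})^*\sum_\iota\beta H^\iota\,I^{\otimes N}\le\beta H_N+\frac{CN}{(\delta A)^2}.
\end{equation}
The same holds with $\beta\eps-hq$ in place of $\beta\eps$, if $|h|\le\beta$.

\begin{lemma}\label{torus}
There is a constant $C$ such that for $A\ge100$ and small $T$,
\[
\frac{\log Z_\TT(\zeta e^{-C/A},h)}{(1+2A^{-1/2})^2\,n_*}\le\cP_T(\zeta,h)\le
\frac{\log Z_\TT(\zeta e^{C/A},h)}{(1-2A^{-1/2})^2\,n_*}.
\]
\end{lemma}

\begin{proof}
Take $\delta=A^{-1/2}$. The upper bound follows from \eqref{IMS} and the min-max principle in Fock space.

For the lower bound choose $\chi$ supported in a square of side $(1+\delta)\ell$, with $\sum_{j\in\ZZ^2}\chi^2(\cdot+\ell j)=1$ and $|\nabla\chi|\le C/(\delta\ell)$. Multiplication by $\chi$ maps periodic functions isometrically to Dirichlet functions on this square. It does not increase the interaction, and it increases $\beta\eps-hq$ by at most $C/A$. So the partition function of the square is at least $Z_\TT(\zeta e^{-C/A},h)$. Now fill $[0,R]^2$ with such squares at mutual distance $\delta\ell$.
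\end{proof}

Momenta on $\TT$ belong to $\frac{2\pi}\ell\ZZ^2$. They are equidistributed near the unit circle in the following sense.

\begin{lemma}\label{lattice}
Let $F(\tau,\theta)$ be continuous and bounded by a Gaussian in $\tau$. As $T\to0$,
\[
\frac z{n_*}\sum_pF\Big(\frac{|p|-1}{\sqrt T},\theta(p)\Big)\longrightarrow\frac\zeta{\sqrt\pi}\iint F\,d\tau\,d\theta .
\]
The same is true for $F\cdot1_{\{|\tau|\le L\}}$.
\end{lemma}

\begin{proof}
By comparing areas, the number of momenta with $\tau\in[j,j+1]$ is $O(\ell^2\sqrt T(1+|j|))$. So it suffices to treat smooth $F$ of compact support. Apply stationary phase in the angle and integrate by parts in the radius. This shows that the Fourier transform of the summand is $O(\sqrt T|x|^{-1/2}(1+\sqrt T|x|)^{-3})$ for $|x|\ge1$. In the Poisson summation formula the terms $x\in\ell\ZZ^2\setminus\{0\}$ are therefore smaller than the main order by a factor $O(\ell^{-1/2})$. The term $x=0$ gives the limit.
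\end{proof}

Finally we specify how positions and directions are measured together. Fix a real radial $g\in C_c^\infty$, supported in the unit disc, with $\|g\|_2=1$. For a large length $r$ put $b=\log r$ and $g_b=b^{-1}g(\cdot/b)$. The coherent state transform
\[
(J\psi)(y,\xi)=\frac1{2\pi}\int g_b(x-y)e^{-i\xi\cdot(x-y)}\psi(x)\,dx,\qquad\xi\in\RR^2,
\]
is an isometry, both on the plane and on a torus of side larger than $2b$. For a normalized $n$-particle function $\Psi$, the \emph{Husimi density} $|J^{\otimes n}\Psi|^2$ defines random positions $y_i$ and directions $\theta_i=\theta(\xi_i)$. For a function $F$ of these we put $\Op(F)=(J^{\otimes n})^*FJ^{\otimes n}$.

\section{Pressure asymptotics for finite range potentials}

We can now state the main result.

\begin{theorem}\label{main}
For fermions and for bosons, and for all $\zeta>0$ and $h\in\RR$,
\[
\lim_{T\to0}\cP_T(\zeta,h)=\cP(\zeta,h).
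\]
\end{theorem}

The picture behind it is as follows. A thermal wave packet is a needle of length $T^{-1/2}$ and width $T^{-1/4}$. Two crossing needles pay an energy of order $T/\nu$, and at density $\rho_*$ each needle crosses about $\nu$ others. This is a mean field situation.

By lemma \ref{torus} it suffices to show that $n_*^{-1}\log Z_\TT\to\cP$ for fixed $A$. The harder half rests on an operator inequality which replaces $v$ by a classical interaction between directions. For $0<\eta<\frac12$ and small $a>0$ let
\[
r=\frac a{\sqrt T},\qquad U=U_0*U_0,\qquad U_0=r^{-2}1_{[-r/2,r/2]^2},
\]
\[
w(\theta)=(1-\eta)(|\sin\theta|-\eta)_+,\qquad
\phi_\eta(x)=\min\Big\{(1-\eta)x,\ \frac{\eta x}4+\frac1\eta\Big\},
\]
and define
\[
\cW=\frac1{\rho_*}\sum_{i<j}U(y_i-y_j)\,w(\theta_i-\theta_j).
\]

\begin{proposition}\label{key}
Fix $A,B\ge1$ and $\eta$. There is $a_0>0$ with the following property. If $0<a<a_0$ and $T$ is small enough, then for all $n$
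\[
\beta H_n\ge\sum_i\phi_\eta(\beta\eps_i)+\Op\big(\min\{\cW,B\nu\}\big)-\eta(\nu+n)
\]
on the full tensor product $L^2(\TT;\CC^2)^{\otimes n}$.
\end{proposition}

We prepare the proof with two lemmas on two particles. Until the proposition is proved, constants $C,c$ depend only on $A$, $\eta$ and $v$. Limits refer to $T\to0$ with all other parameters fixed.

Let $L\ge1$ and $s=L\sqrt T$, and define the one-particle operators
\[
P=1_{\{\eps\le s^2\}},\qquad\kappa=(1-\eta)\eps(1-P),\qquad\omega=(1+\beta\eps)^{1/2}.
\]
On the two-particle space let $G$ be zero on the range of $P\otimes P$ and equal to $(\kappa_1+\kappa_2)^{-1}$ on its complement. Put
\[
X=1+v^{1/2}Gv^{1/2},\qquad t=v^{1/2}X^{-1}v^{1/2}.
\]
Products of plane waves with spinors $u_\pm$ form an orthonormal basis $|\mu\ra$, labelled by two momenta $p,p'$ and two signs. We call $\mu$ \emph{low} if $|\mu\ra$ is in the range of $P\otimes P$. The operators $G$, $X$ and $t$ preserve $K=p+p'$. In the fibre of $K$, written in the variable $x=x_1-x_2$,
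\begin{equation}\label{fibre}
X=1+\ell^{-2}\sum_\mu G(\mu)|e_\mu\ra\la e_\mu|,\qquad
\la\mu|t|\tilde\mu\ra=\ell^{-2}\la e_\mu,X^{-1}e_{\tilde\mu}\ra ,
\end{equation}
where $e_\mu(x)=v(x)^{1/2}e^{ip\cdot x}u_\pm(p)\otimes u_\pm(p')$.

We call $K$ \emph{transversal} if $|K|=2\cos(\alpha/2)$ with $\alpha\in(0,\pi)$ and $\sin\alpha\ge\eta/2$. Then $|p|=|K-p|=1$ has exactly two solutions $p_+$ and $p_-$. In discs of radius $c$ around them,
\[
\tau=(\tau_1,\tau_2)=(|p|-1,\ |K-p|-1)
\]
are smooth coordinates, with Jacobian $\sin\alpha$ at the centres. Hence the low labels form two \emph{clusters}, within distance $Cs$ of $p_\pm$, each with at most $CL^2$ elements. The functions $\omega_1,\omega_2$ change by a bounded factor across a cell of the momentum lattice. Comparison with an integral therefore gives
\begin{equation}\label{lowsum}
\sum_{\mu\text{ low}}(\omega_1\omega_2)^{-3/2}\le C
\end{equation}
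in each transversal fibre. Let $\Pi$ be the projection onto all low labels with transversal $K$.

\begin{lemma}\label{tmatrix}
For small $T$ the following holds uniformly in transversal $K$ and low $\tilde\mu$.
\begin{itemize}
\item[(1)] $|\la\mu|t|\tilde\mu\ra|\le CT/\nu$ for every $\mu$.
\item[(2)] If $\mu$ is low, then $n_*\beta\la\mu|t|\tilde\mu\ra$ equals $(1-\eta)\sin\alpha+o(1)$ when $\mu$ and $\tilde\mu$ are in the same cluster, and $o(1)$ otherwise.
\item[(3)] The operator $F=\omega_2^{-1}\kappa_1^{1/2}Gt\,\Pi\,\omega_1^{-1}\omega_2^{-1}$ satisfies $\|F\|^2\le CT/(\nu^2L)$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $\mu$ \emph{near} if both signs are $+$ and $p$ lies in one of the two discs. For all other labels $G(\mu)\le C(1+|p|^2)^{-1}$, so together they contribute an operator of norm at most $C\|v\|_\infty$ to $X$. For the near labels in either disc,
\[
\ell^{-2}\sum G(\mu)=\gamma+O(1),\qquad\gamma=\frac{\log(1/s)}{2\pi(1-\eta)\sin\alpha}.
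\]
Indeed, $G\le C(|\tau|^2+s^2)^{-1}$, so the strips $|\tau_j|\le Cs$ contribute $O(1)$. Outside them $G=(1-\eta)^{-1}|\tau|^{-2}$. Replacing the sum by an integral with constant Jacobian causes a relative error $O(s/|\tau|+|\tau|)$, which again contributes $O(1)$.

Let $e_\pm$ be the functions $e_\mu$ formed with $p=p_\pm$ and signs $+$. Replacing $e_\mu$ by $e_\pm$ in the near terms of \eqref{fibre} costs at most $C\ell^{-2}\sum G(\mu)|\tau|\le C$. With $E\colon\CC^2\to L^2$, $E(c_+,c_-)=c_+e_++c_-e_-$, we have shown that
\[
X=X_0+\gamma EE^*,\qquad\|X_0\|\le C .
\]
The spinors of $e_+$ and $e_-$ have overlap $\cos^2(\alpha/2)$. Hence $E^*E\ge\sin^2(\alpha/2)\int v\ge c$. From $XE=X_0E+\gamma EE^*E$ we get
\[
X^{-1}E=\gamma^{-1}(E-X^{-1}X_0E)(E^*E)^{-1}.
\]
Since $X\ge1$, this gives $\|X^{-1}E\|\le C/\gamma$. Multiplying the identity by $E^*$ and using this bound, we obtain $E^*X^{-1}E=\gamma^{-1}+O(\gamma^{-2})$. For low labels $\|e_\mu-e_\pm\|\le Cs=o(1/\nu)$. As $\log(1/s)\sim\nu/2$, assertions (1) and (2) follow from \eqref{fibre}.

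For (3) we bound the Hilbert--Schmidt norm in each fibre. By (1) and \eqref{lowsum},
\[
\|F\|^2\le C\,\frac{T^2}{\nu^2}\,\sup_K\sum_\mu\omega_2^{-2}\kappa_1G^2 .
\]
For near labels the summand is at most $C(1+\beta\tau_2^2)^{-1}(\tau_1^2+s^2)^{-1}$. Their sum is thus at most $C\ell^2\sqrt T/s=C\ell^2/L$. For the other labels the summand is at most $C\omega_2^{-2}(1+|p'|^2)^{-1}$, and their sum is at most $C\ell^2\sqrt T$. This proves (3).
\end{proof}

Let $W$ be the operator $\Op(\cW)$ for two particles. Note that $0\le W\le4\pi/(a^2\nu)$.

\begin{lemma}\label{soft}
We have
\[
W\le\beta\,\Pi t\Pi+\frac1\nu\Big(Ca^{1/4}+\frac C{a^2L}+o(1)\Big)\omega_1^2\omega_2^2 .
\]
\end{lemma}

\begin{proof}
Write $\|Y\|_\omega=\|(\omega_1\omega_2)^{-1}Y(\omega_1\omega_2)^{-1}\|$ and $W_2=(P\otimes P)W(P\otimes P)$. Since $\omega\ge L$ on the range of $1-P$,
\[
\|W-W_2\|_\omega\le\frac{2\|W\|}L\le\frac C{a^2L\nu}.
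\]

Expand $\rho_*^{-1}U(y)=n_*^{-1}\sum_k\hat U(k)e^{ik\cdot y}$, where $\hat U(k)=\int Ue^{-ik\cdot y}dy$. As a function of $k\ell\in2\pi\ZZ^2$, the coefficient $\hat U(k)$ is summable and independent of $T$. The operator $\Op(e^{ik\cdot(y_1-y_2)}w(\theta_1-\theta_2))$ does not act on spins. It maps the momenta $(p,p')$ to $(p+k,p'-k)$, with the factor
\[
\iint w(\theta(\xi)-\theta(\xi'))\,\hat g_b(\xi-p-k)\,\hat g_b(\xi-p)\,\hat g_b(\xi'-p'+k)\,\hat g_b(\xi'-p')\,d\xi\,d\xi' ,
\]
where $\hat g_b$ is the unitary Fourier transform. For fixed $k\ell$ we have $b\to\infty$ and $b|k|\to0$. So on low labels the factor is uniformly $w(\theta(p)-\theta(p'))+o(1)$. This is $w(\alpha)+o(1)$ if $K$ is transversal and $o(1)$ otherwise. The overlaps of the old and new spinors tend to one.

It follows that $\|W_2-W_1\|=o(1/\nu)$. Here $W_1$ has the entries $n_*^{-1}w(\alpha)\hat U(p-\tilde p)$ between labels of the same cluster in a transversal fibre, and no other entries.

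Let $W_0$ be obtained from $W_1$ by replacing $\hat U$ by $1$. Within a cluster,
\[
|\hat U(p-\tilde p)-1|\le C(r|p-\tilde p|)^{1/4}\le C(a\,\omega_1\omega_2\tilde\omega_1\tilde\omega_2)^{1/4}.
\]
By \eqref{lowsum} and the Hilbert--Schmidt bound, $\|W_1-W_0\|_\omega\le Ca^{1/4}/\nu$.

Finally, a matrix with all entries equal to one is nonnegative, and $w(\alpha)\le(1-\eta)\sin\alpha$. The clusters have bounded size for fixed $L$. So lemma \ref{tmatrix}(2) gives $W_0\le\beta\Pi t\Pi+o(1/\nu)$. Adding the four estimates finishes the proof.
\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
Put $M=(2B/\eta)^2$ and
\[
\cN=\sum_i\omega_i^2,\qquad\cT=\sum_{i<j}(\Pi t\Pi)_{ij}.
\]
Choose a smooth $\vartheta\colon\RR\to[0,\frac\pi2]$, equal to $\frac\pi2$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let
\[
\mathsf c=\cos\vartheta\Big(\frac\cN{M\nu}\Big),\qquad\mathsf s=\sin\vartheta\Big(\frac\cN{M\nu}\Big).
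\]
Given a unit vector $\Psi$ in the form domain, set $\Phi=(1-\mathsf c)\Psi$. With $Y=X^{-1}v^{1/2}\Pi$ and $D=Gt\Pi$, we expand
\[
0\le\sum_{i<j}\big\|v_{ij}^{1/2}\Psi-Y_{ij}\Phi\big\|^2+\sum_i\Big\|\kappa_i^{1/2}\Big(\Psi+\sum_{j\ne i}D_{ij}\Phi\Big)\Big\|^2 .
\]
The definitions give the two identities
\[
v^{1/2}Y-(\kappa_1+\kappa_2)D=\Pi t\Pi,\qquad Y^*Y+D^*(\kappa_1+\kappa_2)D=\Pi t\Pi .
\]
Therefore
\begin{equation}\label{square}
\Big\la\Psi,\Big(\sum_i\kappa_i+\sum_{i<j}v_{ij}\Big)\Psi\Big\ra
\ge2\operatorname{Re}\la\Psi,\cT\Phi\ra-\la\Phi,\cT\Phi\ra-\mathcal R ,
\end{equation}
where $\mathcal R$ is the sum of $\la\kappa_i^{1/2}D_{ij}\Phi,\kappa_i^{1/2}D_{il}\Phi\ra$ over distinct $i,j,l$.

In each term of $\mathcal R$ insert $\omega_l\omega_j^{-1}$ on the left and its inverse on the right. The term becomes $\la F_{ij}\omega_i\omega_j\omega_l\Phi,F_{il}\omega_i\omega_j\omega_l\Phi\ra$. As $\Phi$ lies in the spectral subspace $\cN\le2M\nu$, lemma \ref{tmatrix}(3) yields
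\[
\beta|\mathcal R|\le\beta\|F\|^2\la\Phi,\cN^3\Phi\ra\le CM^3\nu/L .
\]

The first two terms on the right of \eqref{square} form the expectation in $\Psi$ of
\[
\cT-\mathsf c\cT\mathsf c=\mathsf s\cT\mathsf s+\mathsf c[\mathsf c,\cT]+\mathsf s[\mathsf s,\cT].
\]
The commutators vanish if $n>2M\nu$. Otherwise $\|[\cN,\beta\cT]\|=O(n^2/\nu)=O(\nu)$, because $\omega$ is bounded on the range of $P$. Writing $1-\mathsf c$ and $\mathsf s$ as Fourier integrals in $\cN/(M\nu)$, we see that their commutators with $\beta\cT$ are $O(1)$.

Let $\Xi=\Op(\min\{\cW,B\nu\})$, so that $\Xi\le\sum_{i<j}W_{ij}$. Lemma \ref{soft} gives
\[
\mathsf s\,\beta\cT\,\mathsf s\ge\mathsf s\,\Xi\,\mathsf s-CM^2\nu\Big(a^{1/4}+\frac1{a^2L}+o(1)\Big).
\]
Since $0\le\Xi\le B\nu$ and $(1-\mathsf s)^2\le\cN/(M\nu)$,
\[
\la\Psi,(\Xi-\mathsf s\Xi\mathsf s)\Psi\ra\le2B\nu\|(1-\mathsf s)\Psi\|\le\frac\eta2\big(\nu+\la\Psi,\cN\Psi\ra\big).
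\]
Altogether we have obtained
\[
\beta H_n\ge\sum_i\beta\Big(\eps_i-\kappa_i-\frac\eta2\eps_i\Big)+\Xi-\frac\eta2(\nu+n)
-CM^3\nu\Big(a^{1/4}+\frac1{a^2L}+o(1)\Big).
\]
Choose first $a$ small, then $L\ge2/\eta$ large, and then $T$ small, so that the last term is at most $\eta\nu/2$. The one-particle operator equals $(1-\frac\eta2)\beta\eps$ where $\beta\eps\le L^2$, and $\frac\eta2\beta\eps$ elsewhere. In both cases it is at least $\phi_\eta(\beta\eps)$.
\end{proof}

The remaining step of the upper bound uses a standard large deviation estimate. Let $\mathfrak m_T$ be finite measures on the space of finite positive measures $\mathcal L$ on a compact torus, and let $f_0>0$ be continuous. Suppose that
\begin{equation}\label{laplace}
n_*^{-1}\log\int e^{n_*\int\psi\,d\mathcal L}\,d\mathfrak m_T\longrightarrow\int e^\psi f_0
\end{equation}
for all continuous real $\psi$. Then every bounded, weakly continuous functional $\mathcal F$ satisfies
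\begin{equation}\label{varadhan}
\limsup n_*^{-1}\log\int e^{-n_*\mathcal F}d\mathfrak m_T\le\sup_{f\ge0}\Big\{\int f\Big(1-\log\frac f{f_0}\Big)-\mathcal F(f)\Big\}.
\end{equation}
This follows from \cite[theorem 4.5.3 and lemma 4.3.6]{DZ}. Exponential tightness comes from the choice $\psi=1$.

\begin{proof}[Proof of theorem \ref{main}]
\emph{Upper bound.} Let $\Lambda=z\exp(\eta+hq-\phi_\eta(\beta\eps))$. This is a trace class operator with $\|\Lambda\|=O(z)=o(1)$. By operator concavity of the logarithm, $-\Op(F)\le\log\Op(e^{-F})$ for bounded $F$. Proposition \ref{key} and the Golden--Thompson inequality therefore give
\[
Z_\TT\le e^{\eta\nu}\sum_n\tr\Lambda^{\otimes n}\Op\big(e^{-\min\{\cW,B\nu\}}\big)
=e^{\eta\nu}\int e^{-n_*\mathcal F}d\mathfrak m_T .
\]
Here $\mathfrak m_T$ is the distribution of $\mathcal L=n_*^{-1}\sum_i\delta_{(y_i/\ell,\theta_i)}$ under the Husimi measure of $\bigoplus_n\Lambda^{\otimes n}$. Since $w(0)=0$, the functional is $\mathcal F=\min\{\mathcal E,4\pi B/A^2\}$, where
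\[
\mathcal E(\mathcal L)=\frac12\iint\ell^2U(\ell(y-y'))\,w(\theta-\theta')\,d\mathcal L\,d\mathcal L .
\]
It is bounded, continuous and independent of $T$.

The integral in \eqref{laplace} equals $\det(1\pm\Lambda\Op(e^\psi))^{\pm1}$, with the upper signs for fermions. Its logarithm is $(1+o(1))\tr\Lambda\Op(e^\psi)$. Evaluating this trace in plane waves and using lemma \ref{lattice}, we get \eqref{laplace} with
\[
f_0=\zeta_\eta e^{h\cos2\theta},\qquad\zeta_\eta=\frac{\zeta e^\eta}{\sqrt\pi}\int e^{-\phi_\eta(\tau^2)}d\tau .
\]
Note that $\zeta_\eta\to\zeta$ as $\eta\to0$.

Take $B$ so large that $4\pi B/A^2>\int f_0$. Then the bracket in \eqref{varadhan} is negative wherever the truncation is active, so we may replace $\mathcal F$ by $\mathcal E$. Given $f(y,\theta)$, let $\bar f$ be its convolution in $y$ with $\ell^2U_0(\ell\,\cdot)$. Then
\[
\mathcal E(f)=\frac12\int dy\iint w(\theta-\theta')\bar f(y,\theta)\bar f(y,\theta')\,d\theta\,d\theta' .
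\]
By concavity, the entropy term does not decrease when $f$ is replaced by $\bar f$. So the supremum is at most that of $\Omega_{\zeta_\eta,h}$ with $w$ in place of $|\sin|$.

Now $w\ge|\sin|-2\eta$. By Jensen's inequality, functions on which this functional is nonnegative have mass at most $\zeta_\eta e^{1+|h|}$. Hence
\[
\limsup n_*^{-1}\log Z_\TT\le\cP(\zeta_\eta,h)+O(\eta),
\]
and we let $\eta\to0$.

\emph{Lower bound.} Let $f$ maximize $\Omega_{\zeta,h}$, and put $\lambda=\int f$ and $n=\lfloor\lambda n_*\rfloor$. Fix $L$ and call $p$ low if $||p|-1|\le L\sqrt T$. Constants may now depend on all fixed parameters. All plane waves below carry the spinor $u_+$, and $\eps(p)=(|p|-1)^2$.

Call two low momenta $p,p'$ \emph{admissible} if their angle $\alpha$ satisfies $|\sin\alpha|\ge\nu^{-3}$. For such a pair and $k\in\frac{2\pi}\ell\ZZ^2$ let $\tau=(k\cdot p/|p|,\ k\cdot p'/|p'|)$. Sums over $k$ will be restricted by
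\[
\nu^{10}\sqrt T\le|\tau|\le\nu^{-10},\qquad\min\{|\tau_1|,|\tau_2|\}\ge|\tau|/\nu .
\]
A lattice cell has diameter $O(\sqrt T)$ in the variable $\tau$, and $k\mapsto\tau$ has Jacobian $|\sin\alpha|$. Hence, uniformly in the pair,
\[
\gamma:=\ell^{-2}\sum_k|\tau|^{-2}=(1+o(1))\frac\nu{4\pi|\sin\alpha|}.
\]
Put $c_k=(\gamma\ell^2|\tau|^2)^{-1}$ and redefine $D$ by
\[
D|p,p'\ra=\sum_kc_k\,|p+k,p'-k\ra
\]
on admissible pairs, and by $D=0$ on all other basis vectors. This operator commutes with the exchange of the two particles.

We have $\sum c_k=1$ and $\sum c_k^2\le\max c_k\le C\nu^{-20}$. Moreover $|k|\le2\nu^3|\tau|\le2\nu^{-7}$, so that $L\sqrt T+|k|^2\le C\nu^{-4}|\tau|$. It follows that neither $p+k$ nor $p'-k$ is low, and that
\begin{equation}\label{paircost}
\beta\sum_kc_k^2\big(\eps(p+k)+\eps(p'-k)\big)=(1+o(1))\frac\beta{\gamma\ell^2}=(1+o(1))\frac{|\sin\alpha|}{n_*}.
\end{equation}
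For given $p+p'$, the admissible $p$ lie within $C\nu^3\sqrt T$ of two points. So there are at most $C\nu^6$ of them, and $\|D\|\le C\nu^{-7}$. The operator $\mathbf D=\sum_{i<j}D_{ij}$ thus has norm $O(\nu^{-5})$.

For a set of $n$ pairwise admissible momenta $p_1,\dots,p_n$, let $\Psi$ be the normalized antisymmetrized or symmetrized product, and let $\Phi=(1-\mathbf D)\Psi$. In $D_{ij}\Psi$ exactly the particles $i$ and $j$ are not low. Hence $\Psi$ and the vectors $D_{ij}\Psi$ are mutually orthogonal, and the kinetic energy and the quadrupole have no cross terms between them. Also $D|p,p'\ra$ and $D|p',p\ra$ involve disjoint sets of momenta, since $|p-p'|\gg\nu^{-7}$. So no exchange term has to be added to \eqref{paircost}.

For the interaction we use
\[
\|v_{12}^{1/2}\Phi\|\le\|v_{12}^{1/2}(1-D_{12})\Psi\|+\sum_{\{i,j\}\ne\{1,2\}}\|v_{12}^{1/2}D_{ij}\Psi\| .
\]
Each term involves at most four particles. The reduced state of four particles in $\Psi$ is a mixture of antisymmetrized or symmetrized products. Up to a factor $\sqrt{24}$ we may therefore estimate each term on a product of plane waves.

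On the support of $v$, the function $(1-D)|p,p'\ra$ is $O(\ell^{-2}\nu^{-7})$, because $\sum c_k=1$. So the first term is $O(\nu^{-7}/\ell)$. In each of the other terms one of the particles $1,2$ remains a plane wave, so the term is at most $C\ell^{-1}(\sum c_k^2)^{1/2}=O(\nu^{-10}/\ell)$. The total interaction energy of $\Phi$ is thus $O(n^2\nu^{-14}\ell^{-2})=o(T)$.

We have shown that the expectation of $\beta H_n-h\sum q_i$ in $\Phi/\|\Phi\|$ is at most
\[
\mathcal H(p_1,\dots,p_n)+o(\nu),\qquad
\mathcal H=\sum_i\big(\beta\eps(p_i)-hq(p_i)\big)+\frac1{n_*}\sum_{i<j}|\sin(\theta(p_i)-\theta(p_j))| .
\]
Furthermore $\|\Phi\|\ge1$, and the sum of $|\Phi\ra\la\Phi|$ over all admissible sets is at most $\|1-\mathbf D\|^2\le2$. By Jensen's inequality,
\[
Z_\TT\ge e^{-o(\nu)}\,\frac{z^n}{n!}\sum_{(p_1,\dots,p_n)\text{ admissible}}e^{-\mathcal H}.
\]

To evaluate the sum, draw the $p_i$ independently from the low momenta with probabilities $S^{-1}ze^{-\beta\eps(p)}f(\theta(p))$. By lemma \ref{lattice}, the normalizing constant is $S=(1+o(1))n_*\lambda\zeta_L$ with $\zeta_L=\zeta\pi^{-1/2}\int_{-L}^Le^{-\tau^2}d\tau$, and the law of $\theta(p_i)$ converges to $\lambda^{-1}f\,d\theta$. By comparing areas, some pair fails to be admissible with probability $O(n^2\nu^{-3})=o(1)$. Stirling's formula and the law of large numbers now give
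\[
\liminf n_*^{-1}\log Z_\TT\ge\lambda(1+\log\zeta_L)+\int f\,(h\cos2\theta-\log f)-\frac12\int f\,(|\sin|*f).
\]
As $L\to\infty$ the right side tends to $\cP(\zeta,h)$. Lemma \ref{torus} with $A\to\infty$ completes the proof.
\end{proof}

\section{Application to nematic order}

We first locate the transition at positive temperature. The particle density and the quadrupole density are
\[
\rho(T,\zeta,h)=\rho_*\,\zeta\partial_\zeta\cP_T,\qquad Q(T,\zeta,h)=\rho_*\,\partial_h\cP_T ,
\]
where either one-sided derivative may be taken. Put $\lambda_c=3\pi/2$ and $\zeta_c=\lambda_ce^3$. Note that $\lambda_c\rho_*=\frac38T|\log T|$.

\begin{theorem}\label{transition}
\begin{itemize}
\item[(1)] If $\zeta\le\zeta_c$, then $\rho(T,\zeta,0)/\rho_*$ converges to the solution $\lambda\le\lambda_c$ of $\lambda e^{2\lambda/\pi}=\zeta$. Moreover $\cP(\zeta,0)=\lambda+\lambda^2/\pi$, and
\[
\lim_{h\searrow0}\ \limsup_{T\to0}\ |Q(T,\zeta,h)|/\rho_*=0 .
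\]
\item[(2)] If $\zeta>\zeta_c$, then $\liminf_{T\to0}\rho(T,\zeta,0)/\rho_*>\lambda_c$, and
\[
\lim_{h\searrow0}\ \liminf_{T\to0}\ Q(T,\zeta,h)/\rho_*>0 .
\]
\end{itemize}
\end{theorem}

In view of theorem \ref{main} this is a statement about maximizers. The following lemma is the version of the result of \cite{MR} in which the density is free to vary.

\begin{lemma}\label{onsager}
If $\zeta\le\zeta_c$, the constant $\lambda$ is the only maximizer of $\Omega_{\zeta,0}$. If $\zeta>\zeta_c$, every maximizer has $\int f>\lambda_c$ and $\int fe^{2i\theta}\ne0$.
\end{lemma}

\begin{proof}
For a probability density $m$ put
\[
S=\int m\log m,\qquad a_j=\Big|\int me^{2ij\theta}\Big|^2,\qquad V=\sum_{j\ge1}\frac{3a_j}{4j^2-1}\le\frac32 .
\]
The Fourier series of $|\sin|$ gives $\int m\,(|\sin|*m)=\frac2\pi(1-\frac23V)$.

The dual form of the Lebedev--Milin inequality states that the entropy of a probability density on the circle is at least $\sum_{j\ge1}|c_j|^2/j$, where $c_j$ are its Fourier coefficients; see \cite{OPS,MR}. We apply it to the law of $2\theta$, whose entropy is at most $S$, and get $S\ge\sum a_j/j$. Since $3/(4j^2-1)\le2/(5j)$ for $j\ge2$,
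\begin{equation}\label{LM}
V\le\tfrac15(3a_1+2S).
\end{equation}

We also need the bound $\log\int e^{x\cos\theta}d\theta\le\sqrt{x^2+4}-2$, cf.\ \cite{Am}. To see it, note that the derivative $y$ of the left side solves $y'=1-y/x-y^2$. The derivative $x/\sqrt{x^2+4}$ of the right side is a supersolution, and both vanish at $0$. By Legendre duality $S\ge2-2\sqrt{1-a_1}$. Together with \eqref{LM} this gives
\begin{equation}\label{LM2}
V\le S-\tfrac3{20}S^2\qquad\text{for }S\le2 .
\end{equation}

Let $\lambda e^{2\lambda/\pi}=\zeta$ and write $f=\lambda xm$ with $x\ge0$. A direct computation shows that
\begin{equation}\label{gap}
\frac{\Omega_{\zeta,0}(\lambda)-\Omega_{\zeta,0}(f)}\lambda
=\big[x\log x-x+1+xS\big]+\frac\lambda{\lambda_c}\Big[\frac32(x-1)^2-x^2V\Big].
\end{equation}
The first bracket is positive unless $(x,S)=(1,0)$. For the first assertion it is therefore enough to show the same for the sum $\Sigma$ of the two brackets. We distinguish four cases.
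\begin{itemize}
\item Let $S\le2$ and $x<7$. By \eqref{LM2},
\[
xS-x^2V\ge-(x-1)xS+\tfrac3{20}(xS)^2\ge-\tfrac53(x-1)^2 .
\]
We combine this with the elementary inequality $x\log x-x+1\ge\frac{3(x-1)^2}{2(x+2)}$. As $\frac3{2(x+2)}>\frac16$, we get $\Sigma>0$ for $x\ne1$. For $x=1$ we have $\Sigma\ge\frac3{20}S^2$.
\item Let $S\le2$ and $x\ge7$. Then $V\le\min\{S,\frac75\}$, so $xS-x^2V\ge-\frac75x(x-1)$. Hence $\Sigma\ge(x-1)\big(\log x-\frac{12}5+\frac{x-1}{10}\big)>0$.
\item Let $S\ge\frac94$. From $V\le\frac32$ we get $\Sigma\ge x\log x-\frac74x+\frac52\ge\frac52-e^{3/4}>0$.
\item Let $2\le S\le\frac94$. Inserting $V\le\frac15(3+2S)$ gives a lower bound for $\Sigma$ which is affine in $S$. Its endpoints correspond to $(S,V)=(2,\frac75)$ and $(\frac94,\frac32)$, where it is positive by the previous cases.
\end{itemize}

Now let $\zeta>\zeta_c$, so that $\lambda>\lambda_c$. For $x=1$ and $m=1+2\epsilon\cos2\theta$, the right side of \eqref{gap} is $(1-\lambda/\lambda_c)\epsilon^2+o(\epsilon^2)$. Since $\lambda$ is the best constant, no maximizer is constant. Comparing a maximizer $f=\lambda'm$ with the constant $\lambda'$ gives $S\le(\lambda'/\lambda_c)V$. As $V<S$ whenever $S>0$, we conclude that $\lambda'>\lambda_c$.

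By \eqref{EL}, $f=\zeta e^{-\varphi}$, where $\varphi=|\sin|*f$ has period $\pi$ and solves $\varphi''+\varphi=\frac{2\zeta}\pi e^{-\varphi}$. A nonconstant periodic solution of this equation is even about its extrema and strictly monotone on half periods. Suppose its minimal period were $\pi/j$ with $j\ge2$. Then $f(\cdot/j)$ would have the same mass and entropy as $f$, but a larger $V$, which is impossible. So after a rotation $f$ is even and strictly decreasing on $(0,\frac\pi2)$. This implies $\int f\cos2\theta>0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{transition}]
The convex functions $\cP_T$ converge to $\cP$. Hence all limit points of their one-sided derivatives lie between the one-sided derivatives of $\cP$. By compactness, the latter are the extreme values of $\int f$, respectively of $\int f\cos2\theta$, over all maximizers. As $h\searrow0$, both one-sided derivatives of $\cP$ in $h$ tend to the right derivative at $0$. By rotation invariance this is the maximum of $|\int fe^{2i\theta}|$ over the maximizers of $\Omega_{\zeta,0}$. Now apply lemma \ref{onsager}.
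\end{proof}

We turn to states of low energy, for which no external field is needed. From now on $v\colon\RR^2\to[0,\infty]$ is any even measurable function that does not vanish almost everywhere. Hard cores are allowed. For a normalized $N$-particle function $\Psi$ define the \emph{nematic order on scale $r$} by
\[
\cO_r(\Psi)=\frac1N\,\bE\sum_{\square}\Big|\sum_{i:\,y_i\in\square}e^{2i\theta_i}\Big|\ \le1 .
\]
Here $\square$ runs through the cells of a square grid of mesh $r$. The expectation refers to the Husimi density and to a uniform shift of the grid. Thus $\cO_r$ is close to $1$ when almost all particles move nearly along an axis that is common to their cell.

\begin{theorem}\label{order}
Consider a sequence of normalized $N$-particle functions $\Psi$ in Dirichlet squares $[0,R]^2$, with any symmetry, and lengths $r\le R$ tending to infinity. Let $\rho=N/R^2$ and $e=\la\Psi,H_N\Psi\ra/N$. If
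\[
\frac{\rho r^2}{\log r}\to\infty\qquad\text{and}\qquad er^2\to0,
\]
then $\cO_r(\Psi)\to1$.
\end{theorem}

\begin{proof}
Decreasing $v$, we may assume that it is bounded and compactly supported. Fix small $\eta,\delta>0$ and a large $m$. We use proposition \ref{key} with $A=1$, $B=2m^2$ and a number $a<\min\{a_0,\delta\}$ such that $1/a$ is an integer. The auxiliary temperature is $T=(a/r)^2$, so $\ell=r/a$ and $\nu\sim2\log r$.

For $n$ points on $\TT$, let $n_\square$ be the number of points in a cell, and let
\[
d_\square=n_\square-\Big|\sum_{y_i\in\square}e^{2i\theta_i}\Big| .
\]
Define $d\in[0,1]$ as the average of $n^{-1}\sum d_\square$ over the shifts of the grid. With sums over the pairs in a cell,
\[
d_\square^2\le n_\square^2-\Big|\sum_{y_i\in\square}e^{2i\theta_i}\Big|^2=4\sum_{i<j}\sin^2(\theta_i-\theta_j)\le4\sum_{i<j}w(\theta_i-\theta_j)+4\eta n_\square^2 .
\]
There are $a^{-2}$ cells, and two points share a cell with probability $r^2U(y_i-y_j)$. Taking square roots and applying the Cauchy--Schwarz inequality, we find
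\begin{equation}\label{defect}
\cW\ge\pi\nu^{-1}n^2\,(d-2\sqrt\eta)_+^2 .
\end{equation}

Let $n_0=\lceil m\nu\rceil$ and suppose that $n\ge n_0$. For a uniformly chosen set $S$ of $n_0$ particles we have $H_n\ge\frac n{n_0}\bE_SH_S$, because $v\ge0$. Proposition \ref{key} gives
\[
\beta H_S\ge\Op(\min\{\cW_S,B\nu\})-n_0 .
\]
Fix the positions and directions. By \eqref{defect}, $\cW_S$ has mean at least $mn_0(d-2\sqrt\eta)_+^2$, and this number is at most $B\nu$.

The variance of $\cW_S$ is $O(n_0^3/\nu^2)=O(\nu)$. Indeed, each pair contributes $O(1/\nu)$, and the contributions of disjoint pairs have covariance $O(n^{-1}\nu^{-2})$. So the truncation changes our lower bound for the mean by $O(\sqrt\nu)$ only, and for large $r$
\[
\beta H_n\ge n\Op\big(m(d-2\sqrt\eta)_+^2-2\big)\ge n\Op\big(2\sqrt m\,(d-2\sqrt\eta)-3\big).
\]
Including the trivial case $n<n_0$, we have for all $n$
\begin{equation}\label{boxorder}
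\Op(nd)\le2\sqrt\eta\,n+\frac{\beta H_n+3n}{2\sqrt m}+n_0 .
\end{equation}

We apply \eqref{boxorder} to $I^{\otimes N}\Psi$ in each copy of the torus and use \eqref{IMS}. At most $CR^2/r^2$ copies are occupied, so the terms $n_0$ add up to $o(N)$. Also $\beta e=er^2/a^2\to0$. The expected sum of $d_\square$ over all cells of all copies is therefore at most
\[
N\big(2\sqrt\eta+C\delta^{-2}m^{-1/2}+o(1)\big).
\]

It remains to compare $I^{\otimes N}\Psi$ with $\Psi$. Call the set of $y$ such that $\chi_\iota=1$ on the support of $g_b(\cdot-y)$ the core of $\iota$. On this core $J\chi_\iota\psi=J\psi$. Hence the Husimi points which fall into the cores have the same joint law for the two states. For a suitable translate of the partition, the expected number of the other points is at most $C\delta N$. Deleting a point changes $\sum d_\square$ by at most $2$. Finally, $r<\delta\ell$ ensures that no cell meets two cores, or opposite sides of one core on the torus. Consequently
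\[
\limsup\,\big(1-\cO_r(\Psi)\big)\le C\delta+2\sqrt\eta+C\delta^{-2}m^{-1/2},
\]
with an absolute constant $C$. Let $m\to\infty$ and then $\delta,\eta\to0$.
\end{proof}

The repulsion is essential here: the Fermi sea of the ideal gas has $e=O(\rho^2)$ and is isotropic. To apply the theorem to ground states we only need a trial state, and we take the anisotropic crystal of \cite{BRK}.

\begin{corollary}
Suppose that $v(x)\le C|x|^{-2-c}$ for large $|x|$, where $0<c\le1$. Let $\Psi$ be fermionic or bosonic ground states, with $\rho\to0$ and $R\ge\rho^{-2/3}$. Then $\cO_r(\Psi)\to1$ whenever
\[
\rho^{-1/2}|\log\rho|^{1/2}\ll r\ll\rho^{-1/2-c/6}.
\]
\end{corollary}

\begin{proof}
The square contains $N$ disjoint rectangles with sides $\frac12\rho^{-2/3}$ and $\frac12\rho^{-1/3}$, the long side pointing along the first axis. In the middle half of each, take a normalized, rescaled bump function $\chi$. With a unit spinor satisfying $\sigma_1u=u$, put $\psi=(1+\sigma\cdot p)(e^{ix_1}\chi u)$. Then $\|\psi\|\to2$, and
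\[
\|(\sigma\cdot p-1)\psi\|=\|2i\partial_1\chi+\Delta\chi\|=O(\rho^{2/3}).
\]
These orbitals have disjoint supports at mutual distance at least $\frac14\rho^{-1/3}$, and their total density is bounded by $C\rho$. So their antisymmetrized or symmetrized product has energy $O(\rho^{4/3}+\rho^{1+c/3})$ per particle. Theorem \ref{order} applies.
\end{proof}

\end{document}
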